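\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\Av}[1]{\Big\langle #1\Big\rangle}
\newcommand{\hs}{\hat{\sigma}}
\begin{document}
\begin{center}
{\Large\bf Comment on the cooling of an inelastic granular gas:\\
Haff's law from the particle dynamics at finite density}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace{1cm}

\begin{abstract}
\noindent
Ernst has defended Haff's cooling law against Salazar and Brenig by appealing to simulations and to a formal analysis of the BBGKY hierarchy. Later proofs of the law start from the Boltzmann equation. Here it is derived from the particle dynamics of weakly inelastic hard spheres, at fixed density and in the thermodynamic limit, with the Enskog collision frequency. Inelastic collapse is prevented by making a collision elastic when a third sphere almost touches the pair. For the deterministic dynamics the law gives the correct energy loss over a number of mean free times that diverges in the elastic limit. If the spheres also swap velocities, at a rate that vanishes in that limit, the full law holds over arbitrarily many cooling times.
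\end{abstract}

\noindent
Salazar and Brenig \cite{SB} disputed Haff's law \cite{haff} for freely cooling inelastic hard spheres, and proposed a closed hierarchy for the moments of the relative velocity. Elskens \cite{elskens} and Ernst \cite{ernst} objected. Ernst observed that the hierarchy keeps a pair term of order $1/V$ and drops a three-body term of order one. For the validity of Haff's law beyond one mean free time he relied on simulations.

Since then the law has been proved for the homogeneous inelastic Boltzmann equation \cite{MM,AL}, and for nearly homogeneous solutions in a nearly elastic regime \cite{ALT}. These results presuppose molecular chaos. Kinetic equations have been derived for long times for elastic spheres \cite{DHM}, and for the inelastic Lorentz gas \cite{DN}, but at vanishing coverage. I know of no derivation of Haff's law for an infinite system at positive density. This comment supplies one, without a kinetic equation and without assumptions on the correlations at positive times.

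The spheres have unit mass and diameter, and move in a periodic box of volume $V=L^d$, $d\ge2$. They start from the grand canonical equilibrium state $G$ at unit temperature and activity $z$, with averages $\av{\cdots}_0$ and density $n_L\to n$. I take $zb<1$, where $b$ is the volume of a ball of radius one. As $n_L/z$ is the probability that a given such ball contains no centre, $z/(1+zb)\le n_L\le z$. The range $zb<1$ therefore extends at least up to a coverage of $1/8$ for disks and $1/16$ for spheres.

Let $\alpha$ be the coefficient of restitution, $\epsilon=1-\alpha^2\le\frac12$, and $g_{ij}=\vec v_{ij}\cdot\hat r_{ij}$. Constant restitution allows inelastic collapse \cite{DV}. I exclude it by a geometric version of the remedy of Luding and McNamara \cite{TC}. Fix any $0<\delta\le\frac12$, and a smooth function $\theta(r)$ that rises from $0$ for $r\le1+\delta$ to $1$ for $r\ge1+2\delta$. The collision rule is
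\begin{equation}\label{rule}
\vec v_i^{\,\star}=\vec v_i-\tfrac12(1+\alpha_{ij})g_{ij}\hat r_{ij},\qquad
\alpha_{ij}^2=1-\epsilon w_{ij},\qquad
w_{ij}=\prod_{k\ne i,j}\theta(r_{ik})\theta(r_{jk}).
\end{equation}
This is the usual rule unless a third sphere is within a gap $2\delta$ of the pair. The corresponding equilibrium pair density at contact is
\begin{equation}\label{rho}
\rho_L(\hs)=z^2\Av{\prod_k\theta(|\vec r_k|)\,\theta(|\vec r_k-\hs|)}_0\ \longrightarrow\ n^2\chi_\delta\qquad(L\to\infty).
\end{equation}
Replacing $\theta$ by the step at $r=1$ gives the Enskog factor $\chi$, so $\chi_\delta=\chi-{\cal O}(\delta)$. With $\Omega_d$ the area of the unit sphere, the mean free time and the cooling time are
\[
t_0=\sqrt\pi/(\Omega_d\,n\chi_\delta),\qquad t_\epsilon=2d\,t_0/\epsilon .
\]

In point (ii) below, each pair also swaps its velocities at rate $\kappa J(r_{ij})$. Here $J\ge0$ satisfies $\sum_{j\ne i}J(r_{ij})\le1$ in all nonoverlapping configurations, and I write $J_R=\inf_{1\le r\le R\sqrt d}J(r)$. Swaps leave the set of velocities unchanged, so by themselves they neither cool the gas nor make it Maxwellian.

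Let $E(t)$ be the mean kinetic energy. The positive constants $C,\eta_0,s_0,\lambda_0$ depend only on $d$, $z$ and $\theta$. I prove the following.

\begin{itemize}
\item[(i)] For the deterministic dynamics ($\kappa=0$) and all $t\ge0$,
\begin{equation}\label{res1}
\limsup_{L\to\infty}\Big|\frac{E(t)}{E(0)}-\frac1{(1+t/t_\epsilon)^2}\Big|\le C\epsilon^2(1+t/t_0)^2 .
\end{equation}
Thus Haff's law gives the energy loss with vanishing relative error throughout $t_0\le t\ll t_\epsilon$.

\item[(ii)] With swaps, suppose that for some $R>0$
\begin{equation}\label{eta}
\eta\equiv\epsilon+\kappa+\frac1R+\frac{\epsilon}{\kappa J_R}\le\eta_0 .
\end{equation}
Then for all $t\le t_\epsilon\exp\big(s_0\sqrt{\ln(1/\eta)}\big)$,
\begin{equation}\label{res2}
\limsup_{L\to\infty}\Big|(1+t/t_\epsilon)^2\frac{E(t)}{E(0)}-1\Big|\le\eta^{1/3}.
\end{equation}
In the same limit the entropy per volume of the full particle distribution, relative to equilibrium at temperature $(1+t/t_\epsilon)^{-2}$, is at most $\eta^{3/4}$.

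\item[(iii)] For $d=3$, $\kappa=0$ and small $\epsilon$, the relation $\partial_t\mu_k=-2\pi n(1-\alpha^k)\mu_{k+1}$ of Ref.~\cite{SB} is false already for $k=2$. Here $\mu_k=\av{|g_{12}|^k}$ is taken in its large-volume form \cite{ernst}, an average over a random direction and two independent velocities drawn from the one-particle distribution.
\end{itemize}
If $J$ is continuous and positive, any rate with $\epsilon\ll\kappa\ll1$ allows $\eta\to0$. For example, $J\propto r^{-d-3}$, $\kappa=\sqrt\epsilon$ and $R=\epsilon^{-1/(2d+8)}$ give $\eta\le C\epsilon^{1/(2d+8)}$. Letting $\delta\to0$ afterwards yields Haff's law with exactly the Enskog cooling time.

The framework is the relative entropy method of Yau, which Olla, Varadhan and Yau applied to smooth Hamiltonian systems with weak noise \cite{OVY}. Velocity swaps were used as a noise in Ref.~\cite{FFL}. Velocities were shuffled at every collision in the granular simulations of Ref.~\cite{PBS}, and entropy was used for Haff's law at the Boltzmann level in Ref.~\cite{AL}. The two ingredients added here are an exact moment equation without a three-body term, Eq.~(\ref{ident}), and an explicit collision invariant, Eq.~(\ref{psi1}), that cancels the entropy production to first order.

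\vspace{1cm}

I begin with the facts common to (i) and (ii). The motion exists almost surely for all times. Indeed, speeds are bounded by some $v_{\max}$ fixed by the initial energy, and swaps are finite in number on bounded time intervals. Consider two successive inelastic collisions of one sphere, with no swap in between. Either a third sphere must reach the first pair, or that pair must cross the box. Both take a time of at least $\delta/2v_{\max}$. Between inelastic collisions and swaps the motion is elastic, and is defined outside a null set by Alexander's theorem \cite{alex}. The Jacobians computed below do not vanish, so these null sets are avoided at every stage.

From equilibrium I need two properties. They are the only place where the proofs of (i) and (ii) use $zb<1$. First, the infinite-volume Gibbs state is unique for $zb<2$ \cite{HPP}. It is therefore isotropic and is the local limit of $G$, which justifies (\ref{rho}). Second, let a function $\Phi$ of the positions change by at most $\ell(\vec r)\le1$ when a sphere is added at $\vec r$. Then
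\begin{equation}\label{conc}
\ln\av{e^{\Phi-\av{\Phi}_0}}_0\le\frac{z}{1-zb}\int d\vec r\,\ell(\vec r)^2 .
\end{equation}
This is a variant of a bound in Ref.~\cite{MSWW}, and follows by the known coupling method \cite{Wu}. Let spheres be deleted at rate $1$, and inserted at rate $z\,d\vec r$ where there is room. This process, with semigroup $P_s$, is reversible for $G$. Run two copies with the same deletions and insertion attempts. A discrepancy disappears at rate $1$, and a new one can only appear within unit distance of an old one. Hence $|D_{\vec r}P_s\Phi|\le(e^{s(zK-1)}\ell)(\vec r)$, where $D_{\vec r}$ is the change on adding a sphere and $K$ is convolution with the indicator of the unit ball. So $\Upsilon=\int_0^\infty ds\,(P_s\Phi-\av{\Phi}_0)$ obeys $|D_{\vec r}\Upsilon|\le(1-zK)^{-1}\ell$. Since $\|K\|_{L^2}\le b$, reversibility gives, for $0\le\lambda\le1$,
\[
\av{(\Phi-\av{\Phi}_0)e^{\lambda\Phi}}_0
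=z\int d\vec r\,\av{1_{\vec r\ {\rm free}}\,D_{\vec r}\Upsilon\,D_{\vec r}e^{\lambda\Phi}}_0
\le\frac{2z\lambda\int\ell^2}{1-zb}\av{e^{\lambda\Phi}}_0 .
\]
Dividing by the last average and integrating over $\lambda$ proves (\ref{conc}).

\medskip

Next comes the entropy balance. Put $\vec c_i=(1+\gamma t)\vec v_i$ and $d\tau=dt/(1+\gamma t)$, with $\gamma=0$ in point (i) and $\gamma=1/t_\epsilon$ in point (ii). From now on $g_{ij}=\vec c_{ij}\cdot\hat r_{ij}$. In flight $d\vec r_i/d\tau=\vec c_i$ and $d\vec c_i/d\tau=\gamma\vec c_i$. The swaps $\pi_{ij}$ have generator $\kappa e^{\gamma\tau}S$, where $S=\sum_{i<j}J(r_{ij})(\pi_{ij}-1)$. Let $f$ be the full probability density in these variables; it is translation invariant. With $\av{\cdots}$ the average over the process, define
\[
H(\tau)=\av{\ln(f/G)},\qquad
{\cal D}(\tau)=\int\sum_{i<j}J(r_{ij})\big(\pi_{ij}\sqrt f-\sqrt f\big)^2 ,
\]
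where the phase space integral includes the sum over the particle number.

Follow $\ln(f/G)$ along a trajectory. In flight it changes at the rate $\gamma\sum_i(c_i^2-d)+\kappa e^{\gamma\tau}Sf/f$, and $\av{Sf/f}=\int_{f>0}Sf\le0$. A collision is the invertible map $g\to-\alpha_{ij}g$, where $\alpha_{ij}$ depends on positions only. It multiplies the flux measure $|g|\,dg$, and hence the phase volume, by $\alpha_{ij}^2$. It lowers $\frac12\sum_ic_i^2$ by $\epsilon w_{ij}g^2/4$. So $\ln(f/G)$ jumps by
\[
-\ln(1-\epsilon w_{ij})-\epsilon w_{ij}g^2/4\le\epsilon w_{ij}(1+\epsilon-g^2/4).
\]
At a swap it jumps by $\ln(\pi_{ij}f/f)\le2(\sqrt{\pi_{ij}f/f}-1)$, which contributes at most $-\kappa{\cal D}$ per unit time on average. Altogether,
\begin{equation}\label{bal}
H(\tau)+\kappa\int_0^\tau{\cal D}\le\epsilon\Av{\sum_{\rm coll}w\,(1+\epsilon-g^2/4)}
+\gamma\int_0^\tau\Av{\sum_i(c_i^2-d)} .
\end{equation}
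The first sum runs over the collisions up to time $\tau$, and $g$ has its incoming value.

\medskip

Entropy does not directly control quantities at contact, so the collision sum must be turned into a bulk average. Let $\psi(\vec c,\vec c_*,\hs)$ be bounded, invariant under orthogonal transformations, and invariant under the exchange $(\vec c,\vec c_*,\hs)\to(\vec c_*,\vec c,-\hs)$. In its arguments write $g=(\vec c-\vec c_*)\cdot\hs$. For $r\ge1$, consider the line through $\vec r$ with direction $\vec c-\vec c_*$. If it cuts the unit sphere, let $\hs$ be the intersection nearest to $\vec r$, and put $\Psi(\vec r,\vec c,\vec c_*)=\psi(\vec c,\vec c_*,\hs)$. Otherwise put $\Psi=0$. With $\Psi_{ij}=\Psi(\vec r_{ij},\vec c_i,\vec c_j)$ and $W_{ij}=[1-\theta(r_{ij})]w_{ij}$, define
\[
B_\psi=\sum_{i<j}W_{ij}\Psi_{ij},\qquad
F_\psi=\sum_{i<j}\Psi_{ij}\sum_k\vec c_k\cdot\nabla_kW_{ij}.
\]
In flight the line and the point $\hs$ stay fixed. When $i$ or $j$ hits a third sphere, $W_{ij}=0$. The three-body term, which dominates the moments discussed in Ref.~\cite{ernst}, therefore vanishes identically for $B_\psi$. What remains is the exact equation
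\begin{equation}\label{ident}
\Av{\sum_{\rm coll}w\,(\psi^{\rm in}-\psi^{\rm out})}
=\av{B_\psi(0)-B_\psi(\tau)}+\int_0^\tau d\tau'\av{F_\psi+\gamma B_{\dot\psi}+\kappa e^{\gamma\tau'}SB_\psi},
\end{equation}
where $\dot\psi=\partial_\lambda\psi(\lambda\vec c,\lambda\vec c_*,\hs)|_{\lambda=1}$ is needed only if $\gamma\ne0$. By the hard core, $|B_\psi|+|SB_\psi|\le CV\sup|\psi|$. Take $\psi=1_{g<0}$, and use $\kappa\le1$ and $E(t)\le E(0)$. This gives
\begin{equation}\label{count}
{\cal N}(\tau)\equiv\Av{\sum_{\rm coll}w}\le CV\Big(1+\int_0^\tau d\tau'e^{\gamma\tau'}\Big).
\end{equation}
In particular, $H$ is bounded on bounded time intervals.

Two averages of $F_\psi$ will be needed. Let $\av{\cdots}_p$ denote the average over independent velocities with distribution $p$, at fixed positions, and let $M$ be the unit Maxwellian. For a smooth $\overline W$ that vanishes for $r\ge2$, integration along the lines on which $\Psi$ is constant gives
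\begin{equation}\label{flux}
\int_{r>1}d\vec r\;\Psi\,(\vec c-\vec c_*)\cdot\nabla\overline W=-\int d\hs\,g\,\psi\,\overline W(\hs).
\end{equation}
In $G$, a sum over pairs becomes $\frac12z^2\int d\vec r_1d\vec r_2$ over two inserted spheres, and $W_{12}$ already excludes their overlap with the others. Translation invariance gives $\sum_{k\ne1,2}\nabla_kW_{12}=-(\nabla_1+\nabla_2)W_{12}$. This averages to zero, because $\overline W=\av{W_{12}}_0$ depends only on $\vec r_{12}$. Since $z^2\overline W(\hs)=\rho_L(\hs)$, Eq.~(\ref{flux}) yields
\begin{equation}\label{mean}
\big\langle\av{F_\psi}_p\big\rangle_0=-\frac V2\int d\hs\,\rho_L(\hs)\av{g\psi}_p .
\end{equation}
For $p=M$ the symmetries of $\psi$ imply $\av{\vec c\,\Psi}_M=-\av{\vec c_*\Psi}_M=A(r)\hat r$. Eq.~(\ref{flux}) with radial $\overline W$ shows that $2A(r)r^{d-1}=\av{g\psi}_M$. The terms with $k\ne i,j$ average to zero. Hence, for almost all positions,
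\begin{equation}\label{zero}
|\av{F_\psi}_M|\le CV|\av{g\psi}_M| .
\end{equation}

\medskip

Bulk averages are controlled by the entropy inequality $\av{\Phi}\le H+\ln\av{e^\Phi}_0$. As there are at most $CV$ spheres, it gives
\begin{equation}\label{energy}
\Big|\Av{\sum_i(c_i^2-d)}\Big|\le C(\sqrt{VH}+H),\qquad \Av{\sum_i(1+c_i^2)}\le C(V+H).
\end{equation}
Call $F=\sum_iF_i$ \emph{local with cutoff} $\Lambda\ge1$ if $F_i$ is a fixed, translation invariant and label independent function of the spheres within distance $4$ of $i$, and
\begin{equation}\label{local}
|F_i|\le Cu_i\min(u_i,\Lambda)^2 .
\end{equation}
Here $u_i$ is one plus the largest speed among those spheres, of which there are at most $m=9^d$. Thus $|F_i|$ is bounded by each of $Cu_i^3$, $C\Lambda u_i^2$ and $C\Lambda^2u_i$. For such $F$,
\begin{equation}\label{first}
|\av F-\av F_0|\le H/\lambda+C\lambda V\qquad(0<\lambda\le\lambda_0/\Lambda).
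\end{equation}
To see this, use $e^x\le1+x+x^2e^{|x|}$ and the first two bounds on $F_i$. They give $\av{\exp\lambda(F_i-\av{F_i}_M)}_M\le e^{C\lambda^2}$ when $|\lambda|\Lambda$ is small. Divide the spheres into a bounded number of classes, with mutual distances above $8$ in each class. Within a class the $F_i$ are independent at fixed positions, so H\"older's inequality gives $\av{\exp\lambda(F-\av F_M)}_M\le e^{C\lambda^2V}$. Adding a sphere changes $\av F_M$ by at most $C$, so (\ref{conc}) applies to $\lambda\av F_M$. The entropy inequality now yields (\ref{first}).

\vspace{1cm}

Concerning point (i): here $\gamma=\kappa=0$ and $\tau=t$. Fix a final time $t_*$ and put $\lambda=6\epsilon(1+t_*)$. If $\lambda>\lambda_0$, then (\ref{res1}) is trivial at $t_*$. Otherwise take $\Lambda=\lambda_0/\lambda$. Let ${\cal E}(t)$ and ${\cal E}_\Lambda(t)$ be the mean collision sums of $wg^2/4$ and of $w\min(g^2,\Lambda^2)/4$. Then $E(0)-E(t)=\epsilon{\cal E}(t)$.

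Apply (\ref{ident}) with $\psi=1_{g<0}$ and with $\psi=\frac14\min(g^2,\Lambda^2)1_{g<0}$. In both cases $\psi^{\rm out}=0$, and $B_\psi$ and $F_\psi$ are local with cutoff $\Lambda$. Under $M$ the variable $g$ is Gaussian with variance $2$. By (\ref{mean}) the two values of $\av{F_\psi}_0/V$ are $\nu_L$ and $\nu_L(1-e^{-\Lambda^2/4})$, where
\[
\nu_L=\frac1{2\sqrt\pi}\int d\hs\,\rho_L(\hs)\ \longrightarrow\ \frac n{2t_0}.
\]
Since $e^{-\Lambda^2/4}\le C\lambda$, Eq.~(\ref{first}) shows that ${\cal N}(t)$ and ${\cal E}_\Lambda(t)$ both differ from $\nu_LVt$ by at most
\[
\Delta(t)=\frac1\lambda\Big[H(t)+\int_0^tH\Big]+C\lambda V(1+t).
\]
Their leading terms cancel in (\ref{bal}), which becomes
\begin{equation}\label{cancel}
0\le H(t)\le\epsilon\,[(1+\epsilon){\cal N}-{\cal E}]\le3\epsilon\Delta(t)+\epsilon^2\nu_LVt .
\end{equation}
As $3\epsilon/\lambda=1/[2(1+t_*)]$, it follows for $t\le t_*$ that
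\[
H(t)\le\frac1{1+t_*}\int_0^tH+C\lambda^2V .
\]
Gronwall's lemma gives $H\le C\lambda^2V$, and so $\Delta(t_*)\le C\lambda V(1+t_*)$. By (\ref{cancel}) the untruncated sum satisfies ${\cal E}_\Lambda\le{\cal E}\le(1+\epsilon){\cal N}$. Therefore
\[
E(0)-E(t_*)=\epsilon\nu_LVt_*+{\cal O}(\lambda^2V),
\]
uniformly in $L$. After division by $E(0)=dn_LV/2$, the first term tends to $2t_*/t_\epsilon$. Since $(1+t_*/t_\epsilon)^{-2}=1-2t_*/t_\epsilon+{\cal O}(\lambda^2)$, this proves (\ref{res1}).

\vspace{1cm}

Concerning point (ii): the bound (\ref{first}) is of order $\sqrt{VH}$, and is too weak once $t$ is comparable with $t_\epsilon$. A bound linear in $H$ is needed. I first show that, because of the swaps, the part of order $\sqrt{VH}$ reduces to a function of the positions and a one-body sum. I then choose $\psi$ so that both cancel.

Let $F$ be local with cutoff $\Lambda$. Define its linear response to the velocity distribution by
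\[
a_i(\vec c)=\partial_\lambda\av{F_i}_{(1-\lambda)M+\lambda\delta_{\vec c}}\Big|_{\lambda=0},\qquad
a(\vec c)=\frac1{n_LV}\Av{\sum_ia_i(\vec c)}_0 ,
\]
where $\delta_{\vec c}$ is the point mass at $\vec c$. The function $a_i$ depends on the positions near $i$. Both functions have zero Maxwellian mean and are bounded by $C\Lambda(1+c^2)$. I claim that, for large $R$ and $L\ge R$,
\begin{equation}\label{BG}
\Av{F-\av F_M-\sum_ia(\vec c_i)}\le C\Lambda H+C\Lambda^2\Big[\frac{V+H}R+\sqrt{(V+H){\cal D}/J_R}\,\Big].
\end{equation}

To prove this, cut the box into equal cubes $Q$, of side between $R/2$ and $R$, volume $|Q|$ and occupation $N_Q$. Suppose $\xi_Q$ depends on the positions in $Q$ only, and changes by at most $1$ when a sphere is added. Put $\tilde\xi_Q=\xi_Q-\av{\xi_Q}_0$. Then $\ln\av{\exp\sum_Q\lambda_Q\tilde\xi_Q}_0\le C|Q|\sum_Q\lambda_Q^2$ for all real $\lambda_Q$: use $|\tilde\xi_Q|\le C|Q|$ where $|\lambda_Q|>1$, and (\ref{conc}) for the other cubes. Average the exponentiated bound over independent Gaussian $\lambda_Q$ of variance $1/(4C|Q|)$, and apply the entropy inequality. The result is
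\begin{equation}\label{square}
\Av{\sum_Q\tilde\xi_Q^{\,2}}\Big/|Q|\le C(H+V/|Q|)\le C(H+V/R^2).
\end{equation}

Call a sphere inner if it is farther than $4$ from the boundary of its cube, and let $F_Q$ be the sum of $F_i$ over the inner spheres of $Q$. By translation invariance and (\ref{energy}), the other spheres contribute at most $C\Lambda(V+H)/R$ to the mean of $F-\av F_M$. The rest of the proof has five steps.

First I symmetrize. Let $\Pi$ be the average over all permutations of the velocities in $Q$, and let $Y_Q=\sum_{k\in Q}(1+c_k^2)$. Both $|F_Q|$ and $|\Pi F_Q|$ are at most $C\Lambda^2\sqrt{N_QY_Q}$. Since $(\Pi\sqrt f)^2$ and $Y_Q$ are symmetric, the Schwarz inequality gives
\begin{align*}
\av{F_Q-\Pi F_Q}&=\int\big[f-(\Pi\sqrt f)^2\big](F_Q-\Pi F_Q)\\
&\le C\Lambda^2\av{Y_Q}^{1/2}\Big[\int N_Q(\sqrt f-\Pi\sqrt f)^2\Big]^{1/2}.
\end{align*}
On functions of $N$ variables, $\sum_{i<j}(1-\pi_{ij})\ge N(1-\Pi)$; this is the spectral gap of random transpositions \cite{DS}. The last integrals therefore sum over $Q$ to at most ${\cal D}/J_R$. With (\ref{energy}), this accounts for the last term of (\ref{BG}).

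At fixed positions I may now use the symmetrized conditional distribution $f_Q$ of the velocities in $Q$. Let $H_Q$ be its entropy relative to $M^{\otimes N_Q}$. The chain rule, superadditivity and convexity of relative entropy give $\av{\sum_QH_Q}\le H$. The entropy inequality gives $\int f_QY_Q\le C(N_Q+H_Q)$.

Second, a cube with $N_Q<n_L|Q|/2$ contributes at most $C\Lambda(|Q|+H_Q)$ to the left side of (\ref{BG}). For such a cube $|Q|\le C(N_Q-n_L|Q|)^2/|Q|$. By (\ref{square}) these cubes contribute at most $C\Lambda(H+V/R^2)$ in all. In the remaining cubes $N_Q$ is comparable with $|Q|$, and exceeds $4m$.

Third, the velocities are made nearly independent by conditioning, as in entropic proofs of de Finetti's theorem \cite{BGK}. Under $f_Q$, let $p_l$ be the distribution of the $(l+1)$th velocity given the first $l$, and let $e_l$ be the mean of its relative entropy $H(p_l|M)$. The $e_l$ are nondecreasing, by symmetry and convexity, and they sum to $H_Q$. So $e_l\le2H_Q/N_Q$ for $l\le N_Q/2$. Consequently some multiple $l$ of $m$, with $l+m\le N_Q/2$, has $e_{l+m}-e_l\le8mH_Q/N_Q^2$. Put $p=p_l$, and let $q$ be the joint distribution of the next $m$ velocities given the first $l$. Its one-particle marginals equal $p$, so the mean of $H(q|p^{\otimes m})$ is
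\[
\sum_{j=0}^{m-1}(e_{l+j}-e_l)\le CH_Q/N_Q^2 .
\]
Each $F_i$ involves at most $m$ velocities, so $\int f_QF_i$ is the mean of $\int qF_i$. For any distributions $q,q'$ one has $\int(\sqrt q-\sqrt{q'})^2\le H(q|q')$, and hence
\[
\Big|\int(q-q')F_i\Big|^2\le2H(q|q')\int(q+q')F_i^2 .
\]
Take $q'=p^{\otimes m}$ and use $|F_i|\le C\Lambda^2u_i$. Then $\int f_QF_Q$ differs from the mean of $\av{F_Q}_p$ by at most $C\Lambda^2(N_Q+H_Q)/\sqrt{N_Q}$. As $d\ge2$, the total error is at most $C\Lambda^2(V+H)/R$.

Fourth, expand $\av{F_i}_p$ about $M$ by telescoping the product measure twice. The remainder is a bounded number of terms, each with two factors $p-M$ and all other factors $p$ or $M$. Using $|F_i|\le C\Lambda u_i^2$ and $\int|p-M|\le2$,
\[
\Big|\av{F_i}_p-\av{F_i}_M-\int p\,a_i\Big|\le C\Lambda\int|p-M|\;\int(1+c^2)|p-M|\le C\Lambda H(p|M).
\]
The last step uses Pinsker's inequality and its weighted form \cite{BV}. With $x=H(p|M)$, they bound the two integrals by $\min(2,\sqrt{2x})$ and $C(\sqrt x+x)$. Since $N_Qe_l\le2H_Q$, the remainders add up to at most $C\Lambda H$.

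Fifth, the mean of $p$ is the one-particle marginal $p_0$ of $f_Q$, and $H(p_0|M)\le H_Q/N_Q$. What is left of the cube's contribution is $\int p_0\,\xi_Q$, where now
\[
\xi_Q(\vec c)=\sum_{i\in Q\ {\rm inner}}a_i(\vec c)-N_Qa(\vec c).
\]
For a suitable constant $C'$, the function $\xi_Q/(C'\Lambda|Q|)$ is bounded by $(1+c^2)/4$. It has zero Maxwellian mean, so the one-particle entropy inequality gives
\[
\int p_0\,\xi_Q\le C\Lambda H_Q+\frac C{\Lambda|Q|}\int d\vec c\,M(\vec c)\,e^{c^2/4}\,\xi_Q(\vec c)^2 .
\]
At fixed $\vec c$, $\xi_Q$ depends only on the positions in $Q$, and adding a sphere changes it by at most $C\Lambda(1+c^2)$. Its equilibrium mean comes from the boundary layer, and is at most $C\Lambda(1+c^2)|Q|/R$ in modulus. Apply (\ref{square}) at each $\vec c$ and integrate. The sum over cubes is then at most $C\Lambda(H+V/R^2)$ on average. This completes the proof of (\ref{BG}).

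\medskip

It remains to choose $\psi$. Comparison of (\ref{bal}) with (\ref{ident}) suggests $-\frac12{\rm sgn}\,g+\frac18g|g|$, which drops by $1-g^2/4$ in an elastic collision. To this one may add any function $\psi_1$ that elastic collisions leave unchanged. This freedom removes the one-body sum.

Let $Z$ be a standard Gaussian variable, and let a bar denote a Gaussian mean. Define
\[
P(x)=\tfrac12\,\overline{|x-Z|\big[1-\tfrac14(x-Z)^2\big]}+\frac{x^2-1}{2\sqrt\pi},\qquad
{\cal T}U(x)=\overline{U\big((x+Z)/\sqrt2\big)} .
\]
Consider the even $C^3$ functions $U$ with bounded $U'''$ and $\overline{U(Z)}=\overline{U''(Z)}=0$. They form a Banach space with norm $\sup|U'''|$. The operator $2{\cal T}$ maps this space into itself, with norm at most $2\cdot2^{-3/2}<1$. The function $P$ belongs to it. Indeed, a Gaussian $g$ of variance $2$ has $\overline{|g|}=2/\sqrt\pi$, $\overline{|g|^3}=8/\sqrt\pi$, and density $1/(2\sqrt\pi)$ at the origin, so
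\[
\overline{P(Z)}=\frac1{\sqrt\pi}-\frac1{\sqrt\pi}=0,\qquad
\overline{P''(Z)}=\frac1{2\sqrt\pi}-\frac3{2\sqrt\pi}+\frac1{\sqrt\pi}=0 .
\]
Hence $U=\sum_{l\ge0}(2{\cal T})^lP$ lies in the space and solves $U-2{\cal T}U=P$. The second of these solvability conditions is what selects the Enskog value of $\gamma$ below.

For a unit vector $\hat e\perp\hs$, let $x,x_*$ be the components of $\vec c,\vec c_*$ along $\hs$, and $y,y_*$ those along $\hat e$. With ${\rm av}_{\hat e}$ the uniform average over $\hat e$, put
\begin{equation}\label{psi1}
\psi_1=\frac1g\,{\rm av}_{\hat e}\Big[U\Big(\frac{x+y}{\sqrt2}\Big)+U\Big(\frac{x_*+y_*}{\sqrt2}\Big)
-U\Big(\frac{x_*+y}{\sqrt2}\Big)-U\Big(\frac{x+y_*}{\sqrt2}\Big)\Big].
\end{equation}
An elastic collision interchanges $x$ and $x_*$. It reverses the sign of the bracket and of $g=x-x_*$, so it leaves $\psi_1$ unchanged. As $U$ is even, $\psi_1$ has the symmetries required of $\psi$. The bracket equals $\frac12g(y-y_*)$ times the mean of $U''((x'+y')/\sqrt2)$ over the rectangle with opposite corners $(x,y)$ and $(x_*,y_*)$. Therefore $\psi_1$ is $C^1$ in the velocities, with $|\psi_1|\le C(1+c+c_*)^2$ and $|\nabla\psi_1|\le C(1+c+c_*)$.

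Averaging the bracket over a Maxwellian $\vec c_*$ gives $U((x+y)/\sqrt2)-{\cal T}U(y)-{\cal T}U(x)$. When $\hs$ is uniform on the unit sphere, so are $\hat e$ and $(\hs+\hat e)/\sqrt2$. Hence
\begin{equation}\label{solve}
\int d\hs\int d\vec c_*M(\vec c_*)\,g\psi_1=\int d\hs\,(U-2{\cal T}U)(\vec c\cdot\hs)=\int d\hs\,P(\vec c\cdot\hs).
\end{equation}

Now set $\Lambda^2=20\ln(1/\eta)$. Let $\zeta$ be a fixed smooth function of $(c^2+c_*^2)/\Lambda^2$ that decreases from $1$ to $0$ as its argument goes from $1$ to $2$. I take
\[
\psi=-\tfrac12\,{\rm sgn}\,g+\zeta\,\big[\tfrac18g|g|+\psi_1\big].
\]
Then $F_\psi$ is local with cutoff $\Lambda$, and $|\psi|+|\dot\psi|\le C\Lambda^2$. The second term of $\psi$ has velocity gradient at most $C\Lambda$. In an elastic collision $\psi^{\rm in}-\psi^{\rm out}=1-\zeta g^2/4$. The actual outgoing velocities differ from the elastic ones by at most $\epsilon|g|$, and $\zeta$ vanishes for both when $|g|>3\Lambda$. So in every collision
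\begin{equation}\label{dom}
1+\epsilon-g^2/4\le\psi^{\rm in}-\psi^{\rm out}+C\epsilon\Lambda^2 .
\end{equation}

Differentiating (\ref{mean}) gives the linear response of $F_\psi$:
\[
a(\vec c)=-\frac1{n_L}\int d\hs\,\rho_L(\hs)\Big[\int d\vec c_*M(\vec c_*)\,g\psi-\av{g\psi}_M\Big].
\]
It enters (\ref{bal}) in the combination
\[
\beta(\vec c)=a(\vec c)+\frac\gamma\epsilon(c^2-d)
=a(\vec c)+n\chi_\delta\int d\hs\,\frac{(\vec c\cdot\hs)^2-1}{2\sqrt\pi}.
\]
Suppose for a moment that $\zeta\equiv1$ and $L=\infty$. Then $\av{g\psi}_M=0$, because $\overline{|g|^3}=4\overline{|g|}$ and $g\psi_1$ is odd under $x\leftrightarrow x_*$. Moreover $\beta\equiv0$, by (\ref{solve}) and the definition of $P$. Restoring the cutoff only affects Gaussian tails as long as $c\le\Lambda/2$. Thus
\[
|\av{g\psi}_M|\le Ce^{-\Lambda^2/4},\qquad
|\beta(\vec c)|\le Ce^{-\Lambda^2/4}+C\Lambda(1+c^2)\big[1_{c>\Lambda/2}+o(1)\big],
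\]
where $o(1)\to0$ as $L\to\infty$, uniformly in $\vec c$. The entropy inequality with $\Phi=\frac14\sum_i(1+c_i^2)1_{c_i>\Lambda/2}$ gives $\av\Phi\le H+CVe^{-\Lambda^2/20}$. With (\ref{zero}) and (\ref{energy}), it follows for large $L$ and all $\tau$ that
\begin{equation}\label{resid}
\Av{\av{F_\psi}_M+\sum_i\beta(\vec c_i)}\le C\Lambda(H+\eta V).
\end{equation}

Insert (\ref{dom}) in (\ref{bal}), and use (\ref{ident}), (\ref{count}), (\ref{BG}) and (\ref{resid}). The term containing ${\cal D}$ is absorbed by the left side of (\ref{bal}), since
\[
C\epsilon\Lambda^2\sqrt{(V+H){\cal D}/J_R}\le\kappa{\cal D}+C^2\epsilon\Lambda^4\,\frac\epsilon{\kappa J_R}\,(V+H).
\]
For small $\eta$ one has $\Lambda^4\eta\le1$, and the outcome is
\[
H(\tau)\le C\epsilon\Lambda^2V+C\epsilon\int_0^\tau d\tau'\big[\Lambda H(\tau')+\Lambda^4\eta Ve^{\gamma\tau'}\big].
\]
Here $\epsilon=2dt_0\gamma$ and $e^{\gamma\tau}=1+t/t_\epsilon$. Gronwall's lemma gives
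\begin{equation}
H/V\le C\eta\ln^2(1/\eta)\,(1+t/t_\epsilon)^{C\sqrt{\ln(1/\eta)}} .
\end{equation}
If $s_0$ and $\eta_0$ are small enough, the right side is below $\eta^{3/4}$ in the stated range of times. In the original velocities, $H$ is the entropy relative to equilibrium at temperature $(1+t/t_\epsilon)^{-2}$. The quantity inside the bars in (\ref{res2}) equals $\av{\sum_i(c_i^2-d)}/(dn_LV)$. By (\ref{energy}) its modulus is at most $C\eta^{3/8}\le\eta^{1/3}$, which proves (ii).

\vspace{1cm}

Concerning point (iii): the mean velocity vanishes by momentum conservation, so $\mu_2=2E(t)/E(0)$. Jensen's inequality gives $\mu_3\ge\mu_2^{3/2}$. The relation of Ref.~\cite{SB} with $k=2$ would therefore imply
\[
E(t)/E(0)\le(1+\sqrt2\,\pi n\epsilon t)^{-2}.
\]
On the other hand, (\ref{rho}) gives $\rho_L\le zn_L$, so $\chi_\delta\le z/n\le1+zb<2$. In three dimensions it follows that
\[
1/t_\epsilon=\tfrac23\sqrt\pi\,n\chi_\delta\,\epsilon<\tfrac43\sqrt\pi\,n\epsilon<\sqrt2\,\pi n\epsilon .
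\]
At $t=t_0$ the implied energy falls below Haff's value by an amount of order $\epsilon$, whereas (\ref{res1}) allows only ${\cal O}(\epsilon^2)$. This is a contradiction for small $\epsilon$.

\medskip

In summary, for weakly inelastic spheres with the collision rule (\ref{rule}), Haff's law and its Enskog time scale follow from the particle dynamics at fixed density and infinite volume. Without swaps the proof determines the energy loss to leading order for $t\ll t_\epsilon$, which covers arbitrarily many mean free times. With a vanishing rate of swaps it gives the whole cooling curve, over a number of cooling times that diverges as $\eta\to0$. Both results extend to any activity at which the equilibrium state has an isotropic limit and obeys a bound of the form (\ref{conc}). I have not proved the law for $t\gtrsim t_\epsilon$ without swaps, nor treated $\delta=0$ at fixed $\epsilon$.

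\end{document}
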